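\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\h}{\mathbf{H}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\CLE}{{\rm CLE}}
\newcommand{\BCLE}{{\rm BCLE}}
\newcommand{\wt}{\widetilde}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{state}[theo]{Statement}

\begin{document}

\title[The joint law of CLE percolation interfaces]{The joint law of CLE percolation interfaces and multicolor arm exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give the loops of a $\CLE_{\kappa'}$, $\kappa'\in(4,8)$, independent uniform labels, and call a loop red if its label is at most $p$. Miller, Sheffield and Werner identified the law of the red/blue interface for each fixed $p$. We identify the joint law of these interfaces as $p$ varies: they are distributed as flow lines of a single Gaussian free field, with an explicit angle for each $p$. This follows from a general characterization of pairs of flow lines by their marginal laws and a Markov property.

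We then determine, up to constants, the probabilities of half-plane arm events with any number of colors and arbitrary color probabilities. Only the two-color exponents were known. For the continuum Potts model we obtain the boundary exponents of thin and thick domain walls predicted by Dubail, Jacobsen and Saleur.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about non-simple conformal loop ensembles (CLE) whose loops are colored independently, with more than two colors. We begin with one concrete consequence of our results.

\subsection{A three-color exponent}

Take a $\CLE_{24/5}$ in the upper half-plane $\h$, and give each of its outermost loops one of three colors, uniformly and independently. This is the continuum version of the critical three-state Potts model with free boundary conditions. Fix a sequence of $k$ colors in which consecutive colors differ.

\begin{state}\label{potts}
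As $s\to0$, the probability that $(0,s)$ is joined to $(1,\infty)$ by $k$ arms with this sequence of colors is comparable to $s^{2k(4k-1)/15}$.
\end{state}

The precise definition of the event is in Section~\ref{S13}. Three comments are in order.
\begin{enumerate}
\item The value $2/5$ for $k=1$ follows from \cite{MSW21}. The next values $28/15$, $22/5,\dots$ were predicted in \cite{DJS}.
\item One cannot reduce to two colors by merging the others. A red arm next to a non-red arm has exponent $1$, while a red arm next to a green arm has exponent $28/15$.
\item There is such a formula for every $\kappa'$ and all color probabilities. For $\CLE_6$ with three equally likely colors, the red-green-blue exponent is $(4-3w)(10-9w)/8$, where $w=\frac2\pi\arctan(\sqrt3/5)$.
\end{enumerate}

\subsection{The joint law of the interfaces}

Fix $\kappa'\in(4,8)$ and let $\kappa=16/\kappa'\in(2,4)$. Let $\Gamma$ be the collection of outermost loops of a $\CLE_{\kappa'}$ in $\h$, with independent labels that are uniform on $[0,1]$. For a Borel set $A\subset[0,1]$, an \emph{$A$-chain} is a finite sequence of loops with labels in $A$, each of which intersects the next. For a closed boundary arc $I$, let $K_A(I)$ be the closure of the union of the $A$-chains that meet $I$.

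Suppose that the Lebesgue measure $|A|$ is in $(0,1)$. By \cite{MSW17}, the sets $K_A(\R_-)$ and $K_{A^c}(\R_+)$ are separated by a simple curve $\eta_A$ from $0$ to $\infty$ that lies on the boundary of both. Theorem 1.3 of \cite{MSW21} states that $\eta_A$ is an $\SLE_\kappa(w-2;\kappa-4-w)$, where $w=w(|A|)$ and $w(p)\in[0,\kappa-2]$ is defined by
\begin{equation}\label{w}
p=\frac{\sin(\pi w(p)/2)}{\sin(\pi w(p)/2)+\sin(\pi(\kappa-2-w(p))/2)} .
\end{equation}
The function $w$ is increasing and $w(p)+w(1-p)=\kappa-2$. We write $w(A)$ for $w(|A|)$ and $\eta_p$ for $\eta_{[0,p]}$. Our main result describes all the curves $\eta_p$ together.

\begin{theo}[The interfaces form a fan]\label{fan}
Let $\chi=2/\sqrt\kappa-\sqrt\kappa/2$, and let $h$ be a Gaussian free field (GFF) in $\h$ with boundary values $\pi\chi$ on $\R_-$ and $-\pi\chi$ on $\R_+$. For all $0<p_1<\dots<p_n<1$, the curves $(\eta_{p_1},\dots,\eta_{p_n})$ have the same joint law as the flow lines of $h$ from $0$ to $\infty$ with angles $\theta(p_1),\dots,\theta(p_n)$, where
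\[
\theta(p)=\pi\,\frac{\kappa-2-2w(p)}{4-\kappa}.
\]
\end{theo}

The case $n=1$ is the theorem of \cite{MSW21}, which we use as an input. The idea that the SLE fan of \cite{IG1} should be described by CLE percolation is due to Miller, Sheffield and Werner. They announced a sequel on this in the introduction of \cite{MSW17}, but to our knowledge no proof has appeared. Theorem~\ref{fan} cannot be read off from their coupling of $\Gamma$ with a GFF, because that coupling depends on $p$: red and blue loops are traced by different counterflow lines.

Since $K_A(\R_-)$ and $K_B(\R_+)$ are bounded by two of these interfaces when $A\cap B=\emptyset$, we can also say how clusters of two given colors touch.

\begin{coro}\label{dim}
Let $A,B$ be disjoint, with $|A|,|B|>0$ and $|A|+|B|<1$. Put $m=2\kappa-2w(A)-2w(B)$. Almost surely, $K_A(\R_-)\cap K_B(\R_+)\cap\h$ has Hausdorff dimension
\[
2-\frac{m^2-(4-\kappa)^2}{8\kappa}.
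\]
\end{coro}

For two of the three colors of Statement~\ref{potts}, this dimension is $19/20$.

\subsection{Arm exponents for any number of colors}\label{S13}

Let $A_1,\dots,A_k$ be Borel sets with $0<|A_i|<1$ and $A_i\cap A_{i+1}=\emptyset$. Sets that are not consecutive may overlap in any way. Let $E_s(A_1,\dots,A_k)$ be the event that there are disjoint compact intervals $I_1<\dots<I_k$ in $(0,s)$ and $J_k<\dots<J_1$ in $(1,\infty)$ such that $K_{A_i}(I_i)$ meets $J_i$ for every $i$.

\begin{theo}[Half-plane arm exponents]\label{arms}
For $s\in(0,1/2]$,
\[
\p[E_s(A_1,\dots,A_k)]\asymp s^{\,m(m+\kappa-4)/(4\kappa)},\qquad\text{where}\quad m=\sum_{i=1}^k\big(\kappa-2w(A_i)\big).
\]
The implicit constants do not depend on $s$.
\end{theo}

In particular the exponent does not depend on the order of the arms. The case $k=1$ gives the exponent of \cite{MSW21}. The alternating sequences $A,A^c,A,\dots$ give the half-plane exponents of K\"ohler-Schindler and Lehmkuehler \cite{KL}, who also found the two-color bulk exponents with at least two interfaces and related all of these to the lattice. The bulk one-arm exponent was found in \cite{LSYZ}. These works use only two colors. The description of the interfaces between three colors is raised as a question in \cite{CLWZ}.

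The Potts model corresponds to $q=4\cos^2(\pi\kappa/4)\ge2$ with $\kappa\ge3$, and to spins that are sets of measure $1/q$. Then $w(1/q)=2-\kappa/2$. So an arm of a given spin contributes $2\kappa-4$ to $m$, and an arm that avoids a given spin contributes $8-2\kappa$. For $\kappa=10/3$ this gives Statement~\ref{potts}.

More generally, consider $\ell_1+\ell_2$ arms of given spins in which exactly $\ell_2$ consecutive pairs have the same spin, each such pair being separated by an arm that avoids this spin. Then $m=(2\kappa-4)\ell_1+4\ell_2$, and the exponent equals
\[
h_{1+2(\ell_1-\ell_2),\,1+4\ell_1},\qquad\text{where}\quad h_{r,t}=\frac{(4r-\kappa t)^2-(4-\kappa)^2}{16\kappa}.
\]
This is the prediction of \cite{DJS} for $\ell_1$ thin and $\ell_2$ thick domain walls at the boundary.

All our statements concern the continuum model, and we do not obtain the general multicolor exponents in the bulk; see Section~\ref{S53}.

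Here is the idea behind Theorem~\ref{fan}. Given one interface, the other is sampled on one side of it according to an unknown conformally invariant law. In terms of uniformizing maps, a known random map is thus the composition of a known random map with an independent unknown one. A moment argument shows that such an equation has only one solution. A single map does not determine a curve that touches the boundary, so we first push both interfaces away from $\R_-$ with an auxiliary SLE.

\subsection*{Outline}
\begin{itemize}
\item Section~\ref{S2} states the results on flow lines and CLE percolation that we use, and defines colored boundary conditions.
\item Section~\ref{S3} proves the characterization of pairs of flow lines. It does not involve CLE.
\item Section~\ref{S4} proves Theorem~\ref{fan} and Corollary~\ref{dim}, and finds the law of the interface of one color when the boundary has another color.
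\item Section~\ref{S5} proves Theorem~\ref{arms}.
\end{itemize}

\section{Preliminaries}\label{S2}

\subsection{Flow lines}\label{S21}

In this subsection $\kappa\in(0,4)$. For $u,v>0$, let $\mu(u,v)$ be the law of $\SLE_\kappa(u-2;v-2)$ in $\h$ from $0$ to $\infty$, with force points $0^-$ and $0^+$. We call $u$ and $v$ the left and right \emph{weights}.

By \cite{IG1}, this is a scale-invariant law on simple curves. If $v\ge\kappa/2$, the curve avoids $(0,\infty)$. If $v<\kappa/2$, it meets $(0,\infty)$ in a set that has no isolated point and accumulates at $0$ and at $\infty$, and it almost surely avoids any given point. The same holds on the left. By \cite{IG2}, the time-reversal is a curve of the same kind, each weight staying on its side of the curve.

A \emph{right component} of a simple curve $\eta$ from $0$ to $\infty$ is a component of $\h\setminus\eta$ that lies to its right. It is a Jordan domain bounded by an interval of $\R_+$ and an excursion of $\eta$ away from $\R_+$. We mark the first and the last point of the excursion. This identifies the component with $(\h,0,\infty)$ up to scaling, the excursion being sent to $\R_-$. Left components are defined symmetrically. If $\nu$ is a scale-invariant law on curves from $0$ to $\infty$, then to \emph{sample $\nu$ to the right of $\eta$} means to draw independent copies of $\nu$ in the right components and to concatenate them.

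Let $u_0,\dots,u_n>0$, and put $U_i=u_0+\dots+u_{i-1}$ and $U=U_{n+1}$. Take a GFF with boundary values $\pm\pi(U-2)/(2\sqrt\kappa)$ on $\R_\pm$. Let $\gamma_i$, $1\le i\le n$, be its flow line from $0$ to $\infty$ with angle $\pi(U-2U_i)/(4-\kappa)$. We call $(\gamma_1,\dots,\gamma_n)$ the \emph{fan with weights $(u_0,\dots,u_n)$}.

\begin{theo}[{\cite[Theorem 1.5 and Section 7]{IG1}}]\label{IG}
The curve $\gamma_i$ has law $\mu(U_i,U-U_i)$. Given $\gamma_1,\dots,\gamma_i$, the curve $\gamma_{i+1}$ is obtained by sampling $\mu(u_i,U-U_{i+1})$ to the right of $\gamma_i$. Given $\gamma_{i+1},\dots,\gamma_n$, the curve $\gamma_i$ is obtained by sampling $\mu(U_i,u_i)$ to the left of $\gamma_{i+1}$.
\end{theo}

Theorem~\ref{fan} therefore says that $(\eta_{p_1},\dots,\eta_{p_n})$ is the fan with weights $u_i=w(p_{i+1})-w(p_i)$, where $p_0=0$ and $p_{n+1}=1$.

\subsection{CLE percolation and colored boundary conditions}

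We return to $\kappa\in(2,4)$. For a boundary point $z\neq0$, let $I_z^-$ and $I_z^+$ be the clockwise and counterclockwise boundary arcs from $0$ to $z$. The following combines \cite[Theorem 7.2]{MSW17} with \cite[Theorem 1.3]{MSW21}; see also \cite[Section 4]{MSW21} and \cite[Section 2]{KL}.

\begin{theo}\label{input}
Let $0<|A|<1$.
\begin{enumerate}[(a)]
\item For each $z$, the right boundary of $K_A(I_z^-)$ and the left boundary of $K_{A^c}(I_z^+)$ are almost surely the same simple curve $\eta_A^z$ from $0$ to $z$. Its law is the conformal image of $\mu(w(A),w(A^c))$. Loops that touch it from the left have labels in $A$, and loops that touch it from the right have labels in $A^c$.
\item The curves $\eta_A^z$, for $z$ in a countable dense set, form the branching tree of these target-invariant processes: two branches agree until their targets are separated, and then continue independently.
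\item This tree cuts out Jordan domains, each lying either to the left or to the right of the branches (the true and false loops of a $\BCLE_\kappa$). Every loop of $\Gamma$ lies in the closure of one of them. Given the tree, the labeled configurations in these domains are independent, and each has a conformally invariant law that depends only on $A$ and on the side.
\end{enumerate}
\end{theo}

The cited statements are for two colors. They apply to labels because, given the two-coloring, the labels are independent and uniform on $A$ or on $A^c$.

For a labeled configuration in $\h$, we call the left boundary of $K_T([0,\infty])$ its \emph{$T$-front}. Thus the $T$-front of $\Gamma$ is $\eta_{T^c}$. The closures of its right components are disjoint, because it meets $\R_+$ in a set without isolated points. Together with (c), this gives the following fact.
\begin{equation}\label{star}
\text{A $T$-chain that meets $[0,\infty]$ lies in the closure of one right component of the $T$-front.}
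\end{equation}
All the fronts that we use below are pieces of branches of the tree of Theorem~\ref{input}, for a suitable set $A$, so \eqref{star} holds for them too.

\begin{lemm}\label{markov}
There are scale-invariant laws $P_S$, $0<|S|<1$, on labeled configurations in $\h$ with the following properties.
\begin{enumerate}[(i)]
\item Given $\eta_A$, the configurations in the components of $\h\setminus\eta_A$ are independent. They have law $P_{A^c}$ in the right components. They have law $P_A$ in the left components, once the two marked points are exchanged.
\item Under $P_S$, almost surely, every loop that meets $[-\infty,0]$ has its label in $S$, and $\infty\in K_S([0,\delta])$ for every $\delta>0$.
\end{enumerate}
\end{lemm}

One should think of $P_S$ as having boundary condition $S$ on $\R_-$ and free boundary conditions on $\R_+$.

\begin{proof}
Let $D$ be a right component of $\eta_A$, with marked points $x<y$. By (b), given $\eta_A$, the part of the tree in $D$ is a branching tree started from $y$ with force points at $y$ and $x$. Its law is a conformally invariant function of $(D,x,y)$. The same holds in the left components, and these trees are independent in different components. With (c), this gives the independence in (i) and a conformally invariant law in the right components, which we take as the definition of $P_{A^c}$. By (a), the time-reversal of $\eta_A$ is the interface for $A^c$ from $\infty$ to $0$. The conformal invariance of $\Gamma$ then identifies the law in the left components.

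The first claim in (ii) is part of (a). For the second, take $A=S^c$ and a rational $z\in(x,y)$. The excursion that bounds $D$ is part of $\eta_A^z$, so it is contained in $K_S([0,z])$. An interior point of this excursion is at positive distance from the other right components. By \eqref{star}, it is therefore a limit of points of $S$-chains that lie in $\overline D$ and meet $[x,z]$. The closure of the union of these chains thus contains the whole excursion, including $y$.
\end{proof}

\section{A characterization of pairs of flow lines}\label{S3}

\subsection{Main statement}

\begin{theo}\label{rigid}
Let $\kappa\in(0,4)$ and $a,b,c>0$. Let $(\eta_1,\eta_2)$ be a pair of random simple curves from $0$ to $\infty$. Suppose that there are scale-invariant laws $\nu$ and $\nu'$ on such curves for which:
\begin{enumerate}[(i)]
\item $\eta_1$ has law $\mu(a,b+c)$ and $\eta_2$ has law $\mu(a+b,c)$;
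\item given $\eta_2$, the curve $\eta_1$ is obtained by sampling $\nu$ to the left of $\eta_2$;
\item given $\eta_1$, the curve $\eta_2$ is obtained by sampling $\nu'$ to the right of $\eta_1$.
\end{enumerate}
Then $\nu'=\mu(b,c)$, so that $(\eta_1,\eta_2)$ is the fan with weights $(a,b,c)$.
\end{theo}

This may be compared with the resampling characterization in \cite{IG2}. There the conditional laws are known and determine the joint law. Here they are the unknowns.

\subsection{A cancellation lemma}

Let $\mathcal S$ be the set of holomorphic maps $F:\D\to\D$ of the unit disk with real Taylor coefficients, $F(0)=0$ and $F'(0)>0$. All coefficients of such a map lie in $[-1,1]$.

\begin{lemm}\label{cancel}
If $F$ and $G$ are independent random elements of $\mathcal S$, then the laws of $F$ and $F\circ G$ determine the law of $G$.
\end{lemm}

\begin{proof}
Let $f_n$, $g_n$, $c_n$ be the coefficients of $F$, $G$, $F\circ G$. Then
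\[
c_n=\sum_{j=1}^n f_j\sum_{m_1+\dots+m_j=n}g_{m_1}\cdots g_{m_j}.
\]
Say that $g_{n_1}\cdots g_{n_r}$ has degree $r$ and order $N=n_1+\dots+n_r$. The product $c_{n_1}\cdots c_{n_r}$ equals $f_1^r\,g_{n_1}\cdots g_{n_r}$ plus finitely many terms of the following form: a monomial in the $f_j$ times a monomial in the $g_m$ of order $N$ and degree larger than $r$. Take expectations and use independence. Since $\E[f_1^r]>0$ and the degree is at most $N$, a downward induction on $r$ determines $\E[g_{n_1}\cdots g_{n_r}]$ for all monomials of order $N$. The $g_n$ are bounded, so their mixed moments determine their joint law.
\end{proof}

The case $r=N$ is the multiplicativity of the moments of the derivative, which is used for $\SLE_\kappa(\rho)$ in \cite{AHS}.

\subsection{Proof of Theorem~\ref{rigid}}

Let $\zeta$ have law $\mu(2,a+b+c)$. In each right component of $\zeta$, draw an independent copy of the pair $(\eta_1,\eta_2)$. Concatenating these copies gives two curves $\xi_1$ and $\xi_2$. By (i) and Theorem~\ref{IG}, the pair $(\zeta,\xi_1)$ is the fan with weights $(2,a,b+c)$, and $(\zeta,\xi_2)$ is the fan with weights $(2,a+b,c)$. Hence $\xi_1$ has law $\mu(2+a,b+c)$ and $\xi_2$ has law $\mu(2+a+b,c)$. As $2>\kappa/2$, neither curve meets $(-\infty,0)$.

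A simple curve $\gamma$ from $0$ to $\infty$ that avoids $(-\infty,0)$ has a single left component. Let $\varphi_\gamma$ be the conformal map from $\h$ onto it that fixes $0$, $-1$ and $\infty$. This map determines $\gamma$. By Schwarz reflection, $\varphi_\gamma$ extends to a univalent self-map of $\C\setminus[0,\infty)$. Conjugating by a fixed conformal map from this domain onto $\D$ that sends $-1$ to $0$ and $(-\infty,0)$ to $(-1,1)$, we view $\varphi_\gamma$ as an element of $\mathcal S$.

Given $\xi_2$, the curve $\zeta$ has law $\mu(2,a+b)$ in the left component of $\xi_2$, by Theorem~\ref{IG}. Given $(\zeta,\xi_2)$, the curve $\xi_1$ is obtained by drawing independent copies of $\nu$ in the components between $\zeta$ and $\xi_2$, by (ii). Both rules are conformally invariant. So $\gamma=\varphi_{\xi_2}^{-1}(\xi_1)$ is independent of $\xi_2$, and
\[
\varphi_{\xi_1}=\varphi_{\xi_2}\circ\varphi_\gamma .
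\]

Now let $(\wt\xi_1,\wt\xi_2)$ be the fan with weights $(2+a,b,c)$. Each $\wt\xi_i$ has the same law as $\xi_i$, and $\wt\gamma=\varphi_{\wt\xi_2}^{-1}(\wt\xi_1)$ is independent of $\wt\xi_2$. By Lemma~\ref{cancel}, $\gamma$ and $\wt\gamma$ have the same law. Therefore $(\xi_1,\xi_2)$ is the fan with weights $(2+a,b,c)$.

In particular, given $\xi_1$, the curve $\xi_2$ is obtained by sampling $\mu(b,c)$ to the right of $\xi_1$. But the right components of $\xi_1$ are exactly the right components of the copies of $\eta_1$. So by (iii), given $(\zeta,\xi_1)$, and hence also given $\xi_1$, the curve $\xi_2$ is obtained by sampling $\nu'$ to the right of $\xi_1$. Thus $\nu'=\mu(b,c)$. \qed

\section{Interfaces for several colors}\label{S4}

\subsection{Proofs of Theorem~\ref{fan} and Corollary~\ref{dim}}\label{S41}

Let $A\subset B$ with $0<|A|<|B|<1$. The curve $\eta_A$ lies to the left of $\eta_B$, because $K_A(\R_-)\subset K_B(\R_-)$. We check the hypotheses of Theorem~\ref{rigid} for $(\eta_A,\eta_B)$, with
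\[
a=w(A),\qquad b=w(B)-w(A),\qquad c=w(B^c).
\]
Hypothesis (i) is Theorem~\ref{input}(a).

The curve $\eta_B$ is the $B^c$-front of $\Gamma$. Every $B^c$-chain is an $A^c$-chain. So by \eqref{star}, a $B^c$-chain that meets $\R_+$ lies in the closure of one right component of $\eta_A$. It follows that $\eta_B$ is the concatenation of the $B^c$-fronts of the configurations in these components. By Lemma~\ref{markov}(i), hypothesis (iii) holds, with $\nu'$ the law of the $B^c$-front under $P_{A^c}$.

Symmetrically, $\eta_A$ is the right boundary of $K_A(\R_-)$, and every $A$-chain is a $B$-chain. So $\eta_A$ is obtained by applying one conformally invariant rule to the configuration in each left component of $\eta_B$. This gives (ii). We conclude that
\begin{equation}\label{pair}
(\eta_A,\eta_B)\text{ is the fan with weights }\big(w(A),\,w(B)-w(A),\,w(B^c)\big).
\end{equation}

Now take $p_1<\dots<p_n$. We have just seen that the curves $\eta_{p_j}$ with $j<i$ are determined by $\eta_{p_i}$ and the configurations to its left, and those with $j>i$ by $\eta_{p_i}$ and the configurations to its right. By Lemma~\ref{markov}(i), the sequence $(\eta_{p_i})_i$ is a Markov chain. By \eqref{pair} and Theorem~\ref{IG}, it has the same initial law and the same transitions as the fan. This proves Theorem~\ref{fan}. \qed

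\medskip

For Corollary~\ref{dim}, note that $K_A(\R_-)\cap K_B(\R_+)=\eta_A\cap\eta_{B^c}$. By \eqref{pair}, these two curves are flow lines with angle difference $2\pi g/(4-\kappa)$, where $g=\kappa-2-w(A)-w(B)\in(0,\kappa/2)$. By \cite[Theorem 1.5]{MW}, the part of their intersection that lies in $\h$ has dimension
\[
2-\frac{(g+\kappa/2)(g+4-\kappa/2)}{2\kappa}
\]
almost surely on the event that it is non-empty. As $m=2g+4$, this is the stated value.

Given $\eta_A$, each right component contains a contact point in $\h$ with positive probability, since $g<\kappa/2$, and these events are independent. By scale invariance and Poincar\'e recurrence, this conditional probability is bounded away from $0$ along an infinite sequence of components. So the intersection is almost surely non-empty. \qed

\subsection{Changing the color of the boundary}

The next statement is what allows us to explore arms of different colors one after the other.

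\begin{prop}\label{front}
Let $S$ and $T$ be disjoint sets of positive measure. Under $P_S$, the $T$-front has law
\[
\mu\big(\kappa-w(S)-w(T),\,w(T)\big).
\]
Given this front, the configurations in its right components are independent with law $P_T$.
\end{prop}

\begin{proof}
\emph{Step 1: $T=S^c$.} We realize $P_S$ in a right component $(D,x,y)$ of $\eta_T$. For $z\in(x,y)$, the branch $\eta_T^z$ follows $\eta_T$ up to $y$ and then continues in $D$. Loops of $D$ with labels in $T$ do not touch $\eta_T$. So this continuation is the boundary of the closure of the $T$-chains of $D$ that meet $[z,y]$. Letting $z\downarrow x$, we obtain the $T$-front of $D$, traversed from $y$ to $x$.

The continuation has one force point next to $y$, on the side of the interval $(x,y)$, and one at $x$. By target invariance \cite{SW}, the limiting curve is an $\SLE_\kappa(w(T)-2)$ from $y$ to $x$ with only the first of these force points. By reversibility, the front has law $\mu(2,w(T))$. This is the claimed law, since $w(S)+w(T)=\kappa-2$.

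Each component between the front and $(x,y)$ is a left component of $\eta_T^z$ for $z$ close to $x$. By Theorem~\ref{input}(b) and (c), as in the proof of Lemma~\ref{markov}(i), these components contain conditionally independent configurations with law $P_T$.

\emph{Step 2: $T\subset S^c$ with $|T|<|S^c|$.} Apply Section~\ref{S41} with $A=S$ and $B=T^c$. It shows that the $T$-front under $P_{S^c}$ has law $\mu(w(S^c)-w(T),w(T))$. Moreover $\eta_A$ is determined by $\eta_B$ and the configurations to its left. So given both curves, the right components of $\eta_B$ still contain independent configurations with law $P_T$. In other words, under $P_{S^c}$ and given the $T$-front, its right components contain independent configurations with law $P_T$.

Under $P_S$, by \eqref{star}, the $T$-front is the concatenation of the $T$-fronts in the right components of the $S^c$-front. By Step 1, it is thus obtained by sampling $\mu(w(S^c)-w(T),w(T))$ to the right of a curve of law $\mu(2,w(S^c))$. By Theorem~\ref{IG}, it has weights $2+w(S^c)-w(T)=\kappa-w(S)-w(T)$ and $w(T)$. The statement about its right components follows from the previous paragraph.

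Finally, if $|T|=|S^c|$, then almost surely no label lies in $S^c\setminus T$, and Step 1 applies.
\end{proof}

\section{Arm exponents}\label{S5}

We iterate a moment estimate for one curve. This way of computing exponents goes back to \cite{LSW}, and related estimates for $\SLE_\kappa(\rho)$ appear in \cite{MW,Wu,KL}. We give a full proof of the one that we need.

\subsection{An estimate for one curve}

Put
\[
\Delta(x)=\frac{(x-2)(x+2-\kappa)}{4\kappa},\qquad\text{so that}\quad \Delta(x)=\Delta(\kappa-x).
\]
Let $\eta$ have law $\mu(u,v)$, with $u>0$ and $0<v<\kappa-2$. Note that $v<\kappa/2$. Let $F$ be the event that $\eta$ avoids $[s,1]$. On $F$, let $D$ be the right component that has $[s,1]$ on its boundary. Let $\psi:D\to\h$ be the conformal map that sends the marked points of $D$ to $0$ and $\infty$ and fixes $1$. Set $s'=\psi(s)$.

By reflection, $\psi^{-1}$ is a holomorphic self-map of $\C\setminus(-\infty,0]$. The hyperbolic density of this domain at $x>0$ is proportional to $1/x$. The Schwarz--Pick lemma therefore gives
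\begin{equation}\label{pick}
\psi'(x)\ge\psi(x)/x\quad\text{for }x\in[s,1],\qquad\text{and hence}\quad s'\le s.
\end{equation}

\begin{prop}\label{moment}
Let $V\ge\kappa-v$, and put $b=\Delta(V)-\Delta(v)\ge0$ and $b'=\Delta(u+V)-\Delta(u+v)$. Then $\E[(s')^b1_F]\asymp s^{b'}$ for $s\in(0,1/2]$.
\end{prop}

We write $\rho=V-v$, so that
\[
b=\frac{\rho(\rho+2v-\kappa)}{4\kappa},\qquad b'=b+\frac{\rho u}{2\kappa},\qquad \rho\ge\kappa-2v>4-\kappa .
\]
Let $g_t$ be the Loewner maps of $\eta$, let $W$ be its driving function, and let $L\le W\le R$ be the images of its force points. Thus
\[
dW=\sqrt\kappa\,dB+\frac{u-2}{W-L}\,dt+\frac{v-2}{W-R}\,dt,\qquad dL=\frac{2\,dt}{L-W},\qquad dR=\frac{2\,dt}{R-W}.
\]

\begin{proof}[Proof of the upper bound]
Let $X=g_t(s)$, $Y=g_t(1)$ and $a_\pm=\rho(\rho\pm(4-\kappa))/(4\kappa)$. Both $a_+$ and $a_-$ are positive. Up to the time $\tau$ at which $\eta$ first meets $[s,\infty)$, It\^o's formula shows that
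\[
M_t=\frac{g_t'(s)^{a_+}g_t'(1)^{a_-}}{(Y-X)^{\rho^2/(2\kappa)}}
\Big(\frac{X-W}{Y-W}\Big)^{\frac\rho\kappa}
\Big(\frac{X-L}{Y-L}\Big)^{\frac{\rho(u-2)}{2\kappa}}
\Big(\frac{X-R}{Y-R}\Big)^{\frac{\rho(v-2)}{2\kappa}}
\]
is a local martingale. It is the martingale of \cite{SW} that adds force points with parameters $\rho$ at $s$ and $-\rho$ at $1$. Its initial value is
\[
M_0=(1-s)^{-\rho^2/(2\kappa)}\,s^{\rho(u+v-2)/(2\kappa)}.
\]

On $F$, the component $D$ is closed at time $\tau$. Let $\psi_t=(g_t-R)/(Y-R)$. For $t$ close to $\tau$, this map sends the first marked point of $D$ to $0$ and fixes $1$. Seen from a point of $D$, the harmonic measure of $\R_-$ and of the left side of $\eta[0,t]$ tends to $0$ as $t\uparrow\tau$. Hence the images under $\psi_t$ of the tip and of the left force point tend to $-\infty$, and $\psi_t\to\psi$ uniformly near $[s,1]$. Since $a_++a_-=\rho^2/(2\kappa)$, we get on $F$
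\[
\lim_{t\uparrow\tau}M_t=\frac{\psi'(s)^{a_+}\psi'(1)^{a_-}}{(1-s')^{\rho^2/(2\kappa)}}\,(s')^{\rho(v-2)/(2\kappa)}\ \ge\ s^{-a_+}(s')^{b}.
\]
Here we used \eqref{pick} and the identity $a_++\rho(v-2)/(2\kappa)=b$. By Fatou's lemma,
\[
\E[(s')^b1_F]\le s^{a_+}M_0=(1-s)^{-\rho^2/(2\kappa)}s^{b'}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound]
The expectation is non-decreasing in $s$, so it suffices to treat small $s$. By scaling, we replace $[s,1]$ by $[1,y]$ with $y=1/s$. We now write $X=g_t(1)$ and $Y=g_t(y)$.

\emph{Step 1: a diffusion.} Let $\omega=(R-W)/(R-L)\in[0,1]$, and use $r=\log(R-L)\in\R$ as time. Then $dr=2\,dt/(\omega(1-\omega)(R-L)^2)$. By It\^o's formula, $\omega$ is the diffusion with generator
\[
\mathcal Gf=\frac\kappa4\,\omega(1-\omega)f''+\frac12\big(v(1-\omega)-u\omega\big)f',
\]
instantaneously reflected at the endpoints that it reaches. As long as $\omega>0$, the curve does not hit $\R_+$ again, and
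\begin{equation}\label{XR}
d\log(X-R)=-\frac{2\,dt}{(X-W)(R-W)}\ge-\frac{1-\omega}{\omega}\,dr .
\end{equation}

A direct computation gives
\[
\mathcal G\omega^{\rho/\kappa}=\Big(b\,\frac{1-\omega}\omega-\frac{\rho u}{2\kappa}\Big)\omega^{\rho/\kappa}.
\]
Weighting by the corresponding local martingale replaces $v$ by $V$ in the generator. Let $\E^*$ refer to this new diffusion. It never reaches $0$, because $V>\kappa/2$. By Girsanov's theorem, for every measurable $G\ge0$ and $x\in(0,1]$,
\begin{equation}\label{gir}
\E_x\Big[e^{-b\int_0^r\frac{1-\omega}{\omega}}\,G(\omega_r)\,;\ \min_{[0,r]}\omega>0\Big]
=x^{\rho/\kappa}e^{-\rho ur/(2\kappa)}\,\E^*_x\big[\omega_r^{-\rho/\kappa}G(\omega_r)\big].
\end{equation}
The new diffusion is positive recurrent. Its law at time $r$ converges in total variation to the Beta$(2V/\kappa,2u/\kappa)$ law, which we call $\pi^*$.

\emph{Step 2: closing the component.} For $x\in(0,1)$, let $\wt\eta$ be an $\SLE_\kappa(u-2;v-2)$ with force points at $x-1$ and $x$. With positive probability it avoids $[x,x+1]$. Indeed $v<\kappa/2$, so it can stay close to a given path from $0$ to a point beyond $x+1$ until it hits the boundary there \cite[Section 2.2]{MW}.

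On this event, let $\wt\psi$ map the component adjacent to $[x,x+1]$ onto $\h$, sending $x$ to $0$ and the point at which the component is closed to $\infty$. Let $\Theta\in(0,1]$ be the ratio of the minimum to the maximum of $\wt\psi'$ on $[x,x+1]$. Define $G(x)$ to be the expectation of $\Theta^b$ on this event. Then $0<G(x)\le1$. We set $G(0)=G(1)=0$.

\emph{Step 3: conclusion.} By scaling $\omega$ is stationary, and it spends no time at $0$. So we can fix $r_0$ such that the following event $F_0$ has positive probability: at time $r_0$, the curve has not met $[1,\infty)$ and $\omega_{r_0}>0$. Let $d>0$ be the value of $X-R$ at that time.

Let $r_1=\log y>r_0$, and suppose that $F_0$ holds and that $\omega>0$ on $[r_0,r_1]$. At time $r_1$, apply the map $(g_t-W)/y$. The rest of the curve becomes the curve $\wt\eta$ of Step 2, with $x=\omega_{r_1}$. The point $y$ is sent into $(x,x+1]$, because $Y-R$ is non-increasing. By \eqref{XR}, the point $1$ is sent to $x+\varepsilon$ with
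\[
\varepsilon\ge\frac dy\,\exp\Big(-\int_{r_0}^{r_1}\frac{1-\omega}{\omega}\,dr\Big).
\]
If $\wt\eta$ avoids $[x,x+1]$, then $F$ holds and $s'\ge\wt\psi(x+\varepsilon)/\wt\psi(x+1)\ge\varepsilon\Theta$. The Markov property and \eqref{gir} give
\[
\E[(s')^b1_F]\ \ge\ y^{-b'}e^{\rho ur_0/(2\kappa)}\,
\E\Big[1_{F_0}\,d^{\,b}\,\omega_{r_0}^{\rho/\kappa}\;\E^*_{\omega_{r_0}}\big[G(\omega_{r_1-r_0})\big]\Big].
\]
As $y\to\infty$, the inner expectation tends to $\int G\,d\pi^*>0$. Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{arms}}

Let $D_0=\h$. Given $D_{i-1}$, consider the $A_i$-front of the configuration in $D_{i-1}$. If it avoids $[s,1]$, let $D_i$ be its right component that has $[s,1]$ on its boundary, with marked points $x_i<y_i$. Otherwise stop. Let $F_i$ be the event that $D_1,\dots,D_i$ are defined.

Write $w_i=w(A_i)$. By Lemma~\ref{markov}(i) and Proposition~\ref{front}, given the first $i$ fronts, the configuration in $D_i$ has law $P_{A_i}$ on $F_i$. Given the previous fronts, the $i$th one has law $\mu(u_i,w_i)$ in $D_{i-1}$, where
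\[
u_1=\kappa-2-w_1,\qquad u_i=\kappa-w_{i-1}-w_i\quad\text{for }i\ge2 .
\]

\begin{lemm}\label{event}
The events $E_s(A_1,\dots,A_k)$ and $F_k$ differ by a null set.
\end{lemm}

\begin{proof}
Suppose that $F_k$ holds. Each front has right weight smaller than $\kappa/2$, so
\[
0<x_1<\dots<x_k<s<1<y_k<\dots<y_1<\infty.
\]
Choose small disjoint compact intervals $I_i$ and $J_i$ around $x_i$ and $y_i$. By Lemma~\ref{markov}(ii) applied in $D_i$, we have $y_i\in K_{A_i}(I_i)$. So $E_s$ holds.

Conversely, suppose that $E_s$ holds, with intervals $I_i$ and $J_i$. We show by induction that $D_i$ is defined and that $x_i\le\max I_i$ and $y_i\ge\min J_i$. Assume this for $i-1$, so that $I_i$ and $J_i$ lie in $(x_{i-1},y_{i-1})$.

We first check that every $A_i$-chain that meets $I_i$ belongs to the configuration in $D_{i-1}$. This is trivial for $i=1$. For $i\ge2$, every loop of $\Gamma$ either belongs to that configuration or avoids $D_{i-1}\cup(x_{i-1},y_{i-1})$. A chain can therefore leave $D_{i-1}$ only through a loop of $D_{i-1}$ that touches the front bounding it. By Lemma~\ref{markov}(ii), such a loop has its label in $A_{i-1}$, which is disjoint from $A_i$.

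By \eqref{star}, each of these chains lies in the closure of a right component of the $i$th front, and this closure meets $I_i$. The union of $I_i$ with all such closures is a closed set. It contains $K_{A_i}(I_i)$, so it meets $J_i$. Hence one of these components has a boundary interval that meets both $I_i$ and $J_i$. This component is $D_i$.
\end{proof}

Let $s_0=s$. On $F_i$, let $s_i$ be the image of $s$ under the conformal map from $D_i$ onto $\h$ that sends $x_i$, $1$, $y_i$ to $0$, $1$, $\infty$. By \eqref{pick}, $s_i\le s\le1/2$. Put $w_0=\kappa-2$, and define
\[
V_k=\kappa-w_k,\qquad V_{i-1}=V_i+u_i,\qquad b_i=\Delta(V_i)-\Delta(w_i).
\]
We have $u_1+w_1=w_0$, and $u_i+w_i=\kappa-w_{i-1}$ for $i\ge2$. In both cases $\Delta(u_i+w_i)=\Delta(w_{i-1})$. Also $V_i\ge\kappa-w_i$ for all $i\ge1$, by downward induction: if this holds for some $i\ge2$, then $V_{i-1}\ge\kappa-w_i+u_i\ge w_i+u_i=\kappa-w_{i-1}$.

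Proposition~\ref{moment} therefore applies at each step, with $(u,v,V)=(u_i,w_i,V_i)$. It gives
\[
\E\big[s_i^{b_i}1_{F_i}\big]\asymp\E\big[s_{i-1}^{b_{i-1}}1_{F_{i-1}}\big]\qquad\text{for }1\le i\le k,
\]
where $F_0$ now denotes the whole space. Since $b_k=0$, we get $\p[F_k]\asymp s^{b_0}$. Finally $\Delta(w_0)=0$ and
\[
V_0=\kappa-w_k+\sum_{i=1}^ku_i=\kappa-2+m,
\]
so that $b_0=\Delta(\kappa-2+m)=m(m+\kappa-4)/(4\kappa)$. With Lemma~\ref{event}, this proves Theorem~\ref{arms}. \qed

\subsection{What is not proved here}\label{S53}

For $k\ge2$ arms around an interior point, with cyclically consecutive sets disjoint, we expect the exponent $(m^2-(4-\kappa)^2)/(8\kappa)$, with $m$ as in Theorem~\ref{arms}. This agrees with \cite{KL} for two alternating colors, and with the prediction of \cite{DJS} for the Potts model. Corollary~\ref{dim} establishes it for $k=2$, in the form of a Hausdorff dimension. We have not proved the general case. After cutting an annulus along a first interface, both long sides of the remaining domain carry colored boundary conditions, whereas Proposition~\ref{front} needs one of them to be free.

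We have also not transferred Theorem~\ref{arms} to lattice models. That would require a multicolor version of the arm separation arguments of \cite{KL}.

\end{document}
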